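\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Magnetic Systems which are Zoll at a Single Energy]{On the Rigidity of Magnetic Systems which are Zoll at a Single Energy}
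\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider magnetic systems on closed manifolds of dimension at least three whose flow is Zoll on one energy level. The energy need not be small and the magnetic form need not be symplectic. We first prove a Bott--Samelson theorem, which implies that in odd dimension the manifold is covered by a homotopy sphere. We then show that, on a manifold which is not $2$-connected, the Zoll systems near any given one are determined up to diffeomorphism by finitely many parameters. Finally, we prove that closed complex space forms of complex dimension at least two are locally rigid at each of their Zoll energies: every nearby system which is Zoll at that one energy is again a complex space form. The last two statements are false on surfaces. We also give Zoll systems on products of a complex projective space and a ball quotient.
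\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Spheres carry infinite-dimensional families of metrics all of whose geodesics are closed, by work of Zoll, Weinstein and Guillemin \cite{Be,Gu}. Projective spaces behave differently. On $\R P^n$ only the round metric occurs \cite[Appendix D]{Be}, and the other canonical metrics are infinitesimally rigid by Tsukamoto \cite{Ts} and locally rigid by Kiyohara \cite{Ki}. For magnetic flows, this circle of questions has been studied mainly on surfaces. There, a sequence of Zoll energies tending to zero forces rigidity \cite{AL,AB22}, but one Zoll energy does not. Asselle, Benedetti and Berti found non-trivial examples on the torus \cite{AB21,ABB}, and Bohr and Paternain constructed infinite-dimensional families in every genus \cite{BP}.

In higher dimension, Benedetti, Bimmermann and Sanjay \cite{BBS} proved that a symplectic magnetic system which is Zoll along a sequence of energies tending to zero is almost K\"ahler, and is a complex space form when it is K\"ahler. Their proof expands the flow in the energy, so it does not apply to one given level. The purpose of this paper is to show that, from dimension three on, a single Zoll level is already a very strong constraint.

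\subsection{The Setting}
Let $Q$ be a closed connected manifold of dimension $n\geq3$. A magnetic system on $Q$ is a pair $\mu=(g,\beta)$ of a Riemannian metric and a closed two-form. Its magnetic geodesics solve
\[
\nabla_{\dot\gamma}\dot\gamma=B\dot\gamma,\qquad g(B\,\cdot\,,\cdot)=\beta .
\]
The solutions of speed $\varepsilon$ are reparametrizations of the unit-speed solutions for $(g,\beta/\varepsilon)$. We therefore lose nothing by fixing the speed to be one.

\begin{definition}
The system $\mu$ is \emph{Zoll} if its flow on the unit tangent bundle has the same orbits as a smooth free circle action. Its \emph{index} $\iota$ is the number of conjugate points, with multiplicity, in the interior of a prime orbit.
\end{definition}

The index does not depend on the orbit or on the initial point, see Section \ref{s:index}. We do not require the orbits to be embedded in $Q$ or to have equal lengths.

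\subsection{Two Examples: Complex Space Forms and Their Products}\label{s:examples}
Let $(Q,g,J)$ be a complex space form, that is, a K\"ahler manifold of constant holomorphic sectional curvature $\kappa$. Put $\omega=g(J\cdot,\cdot)$ and $\beta=b\omega$ with $b\in\R$. If $b^2+\kappa\varepsilon^2>0$, the magnetic geodesics of speed $\varepsilon$ lift to circles in the totally geodesic complex curves of the universal cover, and have minimal period $2\pi/\sqrt{b^2+\kappa\varepsilon^2}$, see \cite{Ad}. Thus $(g,b\omega)$ is Zoll when $b^2+\kappa>0$. We call these Zoll systems \emph{standard}.

There is a second family, which we have not found in the literature. Let $Q=\C P^p\times N$, where $\C P^p$ has $\kappa=1$ and $N$ is a closed complex space form with $\kappa=-1$. Take the product metric and
\[
\beta_\varepsilon=\omega_{\C P^p}+\sqrt{1+\varepsilon^2}\,\omega_N .
\]
If $|v_1|^2+|v_2|^2=\varepsilon^2$, the two components of the orbit through $(v_1,v_2)$ have squared frequencies $1+|v_1|^2$ and $1+\varepsilon^2-|v_2|^2$. These are equal, so the flow is Zoll at speed $\varepsilon$. In particular, Zoll levels of arbitrarily low energy occur on manifolds which are not complex space forms, and in \cite{BBS} it is essential that the system stays fixed along the sequence of energies.

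\subsection{The Main Theorems on Arbitrary Manifolds}
The first result extends the Bott--Samelson theorem to magnetic flows.

\begin{bigthm}\label{thmA}
Let $(g,\beta)$ be a Zoll system of index $\iota$ on $Q$.
\begin{enumerate}
\item If $\iota=1$, then $n$ is even.
\item If $\iota\neq1$, then $\beta=d\theta$ with $|\theta|_g<1$, the group $\pi_1(Q)$ is finite, and the universal cover has the integral cohomology ring of a compact rank-one symmetric space.
\item If $\iota\geq2$, then $Q$ is $2$-connected.
\end{enumerate}
In particular, if $n$ is odd, then $Q$ is covered by a homotopy sphere.
\end{bigthm}

The second result says that the flexibility found on surfaces and spheres is exceptional. By Ebin's slice theorem \cite{Eb}, every metric close to $g_0$ has a pull-back $g$, again close to $g_0$, with $\dv_{g_0}g=0$. It is therefore enough to describe the Zoll systems satisfying this gauge condition.

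\begin{bigthm}\label{thmB}
Assume that $Q$ is not $2$-connected and let $\mu_0=(g_0,\beta_0)$ be any Zoll system on $Q$. There are a finite-dimensional space $\cK$ of smooth deformations, with $L^2$-projection $\Pi$, and a neighborhood $\mathcal O$ of $\mu_0$ such that $\mu\mapsto\Pi(\mu-\mu_0)$ is injective on
\[
\{\mu=(g,\beta)\in\mathcal O\mid \mu\text{ is Zoll},\ \dv_{g_0}g=0\}.
\]
\end{bigthm}

The theorem applies whenever $\beta_0$ is not exact. It also applies to every Zoll metric on $\C P^m$ with $m\ge2$, whether or not it is close to the Fubini--Study metric. The proof has two steps.\medskip

\textit{Step 1.} By Theorem \ref{thmA}, all Zoll systems on $Q$ have index at most one. This keeps the orbits of nearby Zoll systems short. The difference of two such systems then lies in the kernel of an X-ray transform, up to a quadratic error.

\textit{Step 2.} Conjugate points may cancel singularities of the X-ray transform. Using the Poincar\'e--Hopf theorem, we find for each covector an orbit along which it is not cancelled. This gives an elliptic estimate, and interpolation absorbs the error.\medskip

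The microlocal part follows ideas of Guillemin--Sternberg \cite{GS} and Stefanov--Uhlmann \cite{SU}. The passage from a linear estimate to local rigidity by interpolation is familiar from \cite{CDS,GL}; see \cite{BMR} for Anosov magnetic flows.

\subsection{The Main Theorem on Complex Space Forms}
Near the standard systems we determine all Zoll systems.

\begin{bigthm}\label{thmC}
Let $\mu_0$ be a standard system on a closed manifold of dimension $2m\geq4$. Then every Zoll system sufficiently close to $\mu_0$ is standard.
\end{bigthm}

\begin{bigcor}\label{corD}
In dimension at least four, the standard systems form a union of connected components of the space of Zoll systems.
\end{bigcor}

Nothing is assumed about the nearby system: it need not be almost K\"ahler, and the class $[\beta]$ may vary. For $m=1$ the theorem fails at every standard system \cite{BP}. Its restriction to Riemannian metrics on $\C P^m$ is due to Kiyohara \cite{Ki}.

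\begin{remark}
Theorem \ref{thmC} is local, and the neighborhood depends on the energy. We do not classify all Zoll systems of index one. Such a classification would decide whether every Zoll metric on $\C P^m$ is canonical. The recent metric Blaschke theorem \cite{OA} treats the narrower class of metrics whose injectivity radius equals the diameter.
\end{remark}

The proof of Theorem \ref{thmC} has three steps.\medskip

\textit{Step 1.} We write the X-ray transform as a sum of two transcendental functions of the Laplacian along complex geodesics, applied to functions which are polynomial in the velocity. For $\kappa\leq0$ and $m\geq2$, the two summands cannot cancel each other.

\textit{Step 2.} We compute $\cK$. For $\kappa\geq0$ it is tangent to the standard systems, and Theorem \ref{thmB} concludes. For $\kappa<0$ it also contains all holomorphic two-forms and holomorphic quadratic differentials, so infinitesimal rigidity can fail.

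\textit{Step 3.} These holomorphic deformations are obstructed at second order, a phenomenon known for Einstein metrics from Koiso \cite{Koi}. Step 1 turns the obstruction into a differential identity, and the Borel density theorem allows us to test this identity on one polynomial tensor.

\subsection{Plan of the Paper}
Sections \ref{s:index} and \ref{s:elliptic} contain the proofs of Theorems \ref{thmA} and \ref{thmB}. The three steps for Theorem \ref{thmC} occupy Sections \ref{s:circles}, \ref{s:linear} and \ref{s:second}.

\subsection{Notation}
Systems are smooth and carry the $C^\infty$-topology. A \emph{deformation} is a pair $f=(h,\sigma)$ of a symmetric two-tensor and a closed two-form. We write $\|f\|$ for its $C^3$-norm and $|f|_s=\|h\|_{H^s}+\|\sigma\|_{H^{s-1}}$. The unit tangent bundles of all metrics are identified radially with one bundle $\pi\colon\Sigma\to Q$. We denote by $\phi_t$ the magnetic flow, by $F$ its generator and by $\cV=\ker d\pi$ the vertical distribution, so that $\cV_v\cong v^\perp$. For a Zoll system, $\ell\colon\Sigma\to(0,\infty)$ is the minimal period.

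\section{Theorem \ref{thmA}: The Index of a Zoll System}\label{s:index}

Unit-speed magnetic geodesics are the critical curves of the action $\mathcal A(\gamma)=\operatorname{length}(\gamma)-\int_\gamma\theta$, where $\theta$ is a local primitive of $\beta$. On normal vector fields, the Hessian of $\mathcal A$ is given by a self-adjoint Sturm--Liouville operator $\cJ$. Let $\ind(v,t)$ be its index on $[0,t]$, with Dirichlet conditions, along the orbit of $v$. The corresponding null space is isomorphic to
\[
C(v,t)=\{w\in\cV_v\mid d\phi_t\,w\in\cV\oplus\R F\},
\]
and the Morse index theorem gives $\ind(v,t)=\sum_{0<s<t}\dim C(v,s)$. For a Zoll system we have $C(v,\ell(v))=\cV_v$. The nullity at time $\ell(v)$ is thus constant, and hence so is $\iota=\ind(v,\ell(v))$.

\begin{lemma}\label{l:short}
Let $\mu$ be Zoll and let $\mu_j\to\mu$ be arbitrary systems. Suppose that $v_j\to v$, that $v_j$ has period $\ell_j>0$ for $\mu_j$, and that $\ind(v_j,\ell_j)\leq1$. Then $\iota\leq1$ and $\ell_j\to\ell(v)$.
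\end{lemma}
\begin{proof}
Since $F$ has no zeros, every finite accumulation point of $(\ell_j)$ is a positive period of $v$. Hence $\liminf\ell_j\geq\ell(v)$. We have $\ind(v,t)=\iota$ for $t$ slightly below $\ell(v)$, and $\ind(v,t)\geq\iota+n-1\geq2$ for $t>\ell(v)$. Both claims follow because the index is lower semicontinuous and increases with $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
(1) If $\iota=1$, each $v$ has exactly one conjugate time $t(v)\in(0,\ell(v))$. It is simple, and it depends continuously on $v$ because the index jumps there. So $v\mapsto C(v,t(v))$ is a continuous line field on the sphere $\Sigma_x\cong S^{n-1}$, and $n$ is even.

(2) Let $c\in[0,\infty]$ be the Ma\~n\'e critical value of the universal cover. It equals the infimum of $\frac12\sup|\theta|^2$ over the primitives $\theta$ of the lift of $\beta$, see \cite{BuP}. We use the following result, contained in the index estimates which prove Theorem A of \cite{As}: almost every energy in $(0,c)$ carries a contractible closed magnetic geodesic whose Morse index for the free-period action is at most one. That index bounds the Dirichlet index from above. Indeed, a normal field can be completed, by a tangential field and a change of period, to a variation through curves of constant speed, and on such variations the two Hessians are positively proportional.

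Suppose that $c\geq\frac12$. Take such energies $e_j\uparrow\frac12$ and apply Lemma \ref{l:short} to $\mu_j=(g,\beta/\sqrt{2e_j})$. We find that $\iota\leq1$, so $\iota=0$, and that the prime orbits are contractible. Now consider
\[
\Sigma_x\times[0,1]\to Q,\qquad (v,t)\mapsto\pi\phi_{t\ell(v)}(v).
\]
As $\iota=0$, this map is a local diffeomorphism for $0<t<1$. Near either end it is a system of polar coordinates around $x$. It therefore induces a covering $S^n\to Q$ sending the meridians to the prime orbits through $x$. These orbits are then not contractible, a contradiction.

Hence $c<\frac12$, and the lift of $\beta$ has a primitive with $\sup|\theta|<1$. The lifted magnetic geodesics are the geodesics of the complete Finsler metric $|v|-\theta(v)$. A minimizing geodesic has index zero, so its $g$-length is at most $\max\ell$. Thus the universal cover is compact, and averaging $\theta$ over the deck group gives a primitive on $Q$. The statement on cohomology follows from the Bott--Samelson theorem of \cite{FLS}, which holds for every periodic Reeb flow on the spherization of $Q$, and in particular for our Finsler geodesic flow.

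(3) If $\iota\geq2$, all closed geodesics of this Finsler metric have Morse index at least two. A non-trivial element of $\pi_1(Q)$ or $\pi_2(Q)$ would give one of index at most one, by minimization or by Birkhoff's minimax.
\end{proof}

The next lemma is the geometric source of ellipticity.

\begin{lemma}\label{l:visible}
Let $\mu$ be Zoll with $\iota\leq1$. For every unit vector $\xi\in T_xQ$ there is a unit vector $v\perp\xi$ such that $\xi\notin C(v,t)$ for all $t\in(0,\ell(v))$.
\end{lemma}
\begin{proof}
Only $\iota=1$ needs an argument. Since $n\geq3$, the line field $C(v,t(v))$ on $\Sigma_x$ is spanned by a continuous unit vector field, and the equator $\Sigma_x\cap\xi^\perp$ is connected. If the claim failed, this field, or its opposite, would equal $\xi$ along the whole equator. It would then point into a hemisphere, where it would have a zero by the Poincar\'e--Hopf theorem.
\end{proof}

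\section{Theorem \ref{thmB}: Ellipticity of the Zoll Condition}\label{s:elliptic}

In this section $Q$ is not $2$-connected, $\mu_0$ is Zoll, and divergences refer to $g_0$.

\subsection{The Linearized Equation}
Let $\mu$ be Zoll, $\gamma$ a prime orbit and $f=(h,\sigma)$ a deformation. Let $\cE(f)$ be the normal field along $\gamma$ which represents the first variation of $\frac12\int_\gamma h(\dot\gamma,\dot\gamma)\,ds-\int_\gamma\alpha$, where $\alpha$ is a local primitive of $\sigma$. If $v=\dot\gamma(0)$ and $w\in T_v\Sigma$, the normal part $Y_w$ of $d\pi\,d\phi_t\,w$ is a periodic solution of $\cJ Y=0$. We define a one-form on $\Sigma$ by
\[
\cI_\mu f(w)=\langle\cE(f),Y_w\rangle_{L^2}.
\]
For a pair $\mathbf f=(h,\alpha)$ put $e(v)\mathbf f=\frac12h(v,v)-\alpha(v)$. Then
\begin{equation}\label{e:xray}
\cI_\mu(h,d\alpha)=du,\qquad u(v)=\int_0^{\ell(v)}e(\phi_tv)\,\mathbf f\,dt .
\end{equation}
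Together with the Hodge decomposition of $\sigma$, this formula extends $\cI_\mu$ to distributions. The Lie derivatives $\mathcal L_W\mu$ belong to the kernel of $\cI_\mu$.

\begin{lemma}\label{l:quadratic}
For Zoll systems near $\mu_0$, the function $\ell$ depends continuously on the system. If $\mu$ and $\mu+f$ are two such systems, then every prime orbit $\gamma$ of $\mu$ carries a periodic normal field $y$ whose graph is a prime orbit of $\mu+f$. With uniform constants,
\[
\|y\|_{C^2}=O(\|f\|),\qquad \cJ y+\cE(f)=O(\|f\|^2),\qquad \|\cI_\mu f\|_{C^0}=O(\|f\|^2).
\]
\end{lemma}
\begin{proof}
By Theorem \ref{thmA}, every Zoll system on $Q$ has index at most one. By Lemma \ref{l:short}, its period function is uniformly close to that of $\mu_0$ once the system is close to $\mu_0$. So $\ell(v)$ is the return time to a fixed local hypersurface through $v$ given by the implicit function theorem. It is therefore continuous in the system as a smooth function, and its values are Lipschitz in the system for the $C^3$-norm.

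It follows that the orbit of $\mu+f$ with the same initial direction as $\gamma$ is a normal graph of size $O(\|f\|)$. Taylor expansion of its Euler--Lagrange equation gives the second estimate. Pairing that estimate with $Y_w\in\ker\cJ$ gives the third.
\end{proof}

\subsection{The Elliptic Estimate}
Set
\[
\cK=\{f=(h,\sigma)\mid \dv h=0,\ \cI_{\mu_0}f=0\}.
\]

\begin{proposition}\label{p:elliptic}
A distributional deformation $f$ with $\dv h=0$ and $\cI_{\mu_0}f$ smooth is smooth. The space $\cK$ is finite-dimensional. For all Zoll systems $\mu$ near $\mu_0$ and all $f$ with $\dv h=0$,
\begin{equation}\label{e:estimate}
|f|_{-1}\leq C\big(\|\cI_\mu f\|_{L^2}+\|\Pi f\|\big).
\end{equation}
\end{proposition}
\begin{proof}
We start with a pair $\mathbf f=(h,\alpha)$ and the function $u$ of \eqref{e:xray}. Fix a covector $(x_0,\xi_0)$ with $\xi_0\ne0$, and let $v_0\perp\xi_0$ be given by Lemma \ref{l:visible} for $\mu_0$. In a local trivialization of $\Sigma$, choose a symbol $\chi(y,v,\xi)\geq0$, homogeneous of degree zero for large $\xi$, positive along the ray through $(x_0,v_0,\xi_0)$ and supported in a small conic neighborhood of it. With a cut-off $\chi_0\ge0$ equal to one near $x_0$, define
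\[
\mathcal N_\mu\mathbf f(x)=\chi_0(x)\int e^{i(x-y)\cdot\xi}\,\chi(y,v,\xi)\,e(y,v)^*\,u(y,v)\,dy\,dv\,d\xi .
\]
Then $\|\mathcal N_\mu\mathbf f\|_{L^2}\leq C\|u\|_{L^2}$, and $\mathcal N_\mu\mathbf f$ is smooth if $u$ is.

We claim that $\mathcal N_\mu$ is a pseudodifferential operator of order $-1$. Insert \eqref{e:xray} and substitute $(y',v')=\phi_t(y,v)$. The result is an operator with phase $(x-y')\cdot\xi$. Its amplitude is an oscillatory integral in $(t,v')$ with phase
\[
\big(y'-\pi\phi_{-t}(y',v')\big)\cdot\xi .
\]
This phase is stationary exactly when the covector $\pi^*\xi$ at $(y,v)$ annihilates $F$ and $d\phi_{-t}\cV$. The first condition says that $\xi\perp v$. In that case $\pi^*\xi$ is the contraction of the twisted symplectic form with the vertical vector $\xi\in\cV_v$. This form is flow-invariant, and the orthogonal of $\cV$ in $T\Sigma$ is $\cV\oplus\R F$. Hence the second condition says that $\xi\in C(v,t)$.

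Fix a small $\delta>0$. If the support of $\chi$ is small and $\mu$ is close to $\mu_0$, there are no stationary points with $t\in[\delta,\ell-\delta]$, so these times contribute a symbol of order $-\infty$. For $|t|\leq2\delta$, modulo $\ell$, the phase is $t\,G(t,y',v')\cdot\xi$ with $G(0,y',v')=v'$. On the support we may use $t$ and $G\cdot\xi/|\xi|$ as two of the coordinates. Stationary phase in these two variables proves the claim. It shows that the principal symbol is a non-negative multiple, positive near $x_0$, of
\[
|\xi|^{-1}\int_{\Sigma_x\cap\xi^\perp}\chi(x,v,\xi)\,e(v)^*e(v)\,dv .
\]
By Lemma \ref{l:quadratic}, the full symbol depends continuously on $\mu$.

Suppose that the principal symbol annihilates $(h,\alpha)$ at a point near $(x_0,\xi_0)$. Then $\frac12h(v,v)-\alpha(v)$ vanishes on an open subset of the connected sphere $\Sigma_x\cap\xi^\perp$, hence on all of it. By parity, $h$ and $\alpha$ vanish on $\xi^\perp$. If also $h(\xi,\cdot)=0$ and $\alpha(\xi)=0$, then $(h,\alpha)=0$. Therefore a finite sum of operators $\mathcal N_\mu$, together with the divergence, is an overdetermined elliptic system. For divergence-free $\mathbf f$ we obtain regularity and, uniformly in $\mu$,
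\[
\|\mathbf f\|_{H^{-1}}\leq C\big(\|u\|_{L^2}+\|\mathbf f\|_{H^{-2}}\big).
\]

Now write $\sigma$ as a harmonic form plus $d\alpha$ with $\alpha$ coexact. The harmonic form and the Liouville mean of $u$ are bounded by $C|f|_{-2}$. The Poincar\'e inequality for $u$ then yields
\begin{equation}\label{e:compact}
|f|_{-1}\leq C\big(\|\cI_\mu f\|_{L^2}+|f|_{-2}\big).
\end{equation}
By Rellich's lemma, $\cK$ is finite-dimensional. If \eqref{e:estimate} failed, there would be $\mu_j\to\mu_0$ and $f_j$ with $|f_j|_{-1}=1$, $\cI_{\mu_j}f_j\to0$ and $\Pi f_j\to0$. A subsequence converges in $|\cdot|_{-2}$, and its limit is non-zero by \eqref{e:compact}. This limit lies in $\cK$ and is orthogonal to $\cK$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Sobolev embedding and interpolation, for $N$ large we have
\begin{equation}\label{e:interpolation}
\|f\|\leq C|f|_{-1}^{2/3}\qquad\text{whenever }\|f\|_{C^N}\leq1 .
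\end{equation}
Let $\mu$ and $\mu+f$ be Zoll systems near $\mu_0$ satisfying the gauge condition. Lemma \ref{l:quadratic} and \eqref{e:estimate} give $|f|_{-1}\leq C|f|_{-1}^{4/3}+C\|\Pi f\|$. On a small neighborhood of $\mu_0$ this implies $|f|_{-1}\leq2C\|\Pi f\|$.
\end{proof}

\section{Theorem \ref{thmC}, Step 1: Integration over Circles}\label{s:circles}

From now on $\mu_0=(g,b\omega)$ is standard and $m\geq2$. Since $[\omega]\neq0$, Section \ref{s:elliptic} applies. The rescaling $(g,\beta)\mapsto(c^2g,c\beta)$ preserves the orbits, so we assume $\kappa\in\{1,0,-1\}$. Changing the sign of $J$, we also assume $b\geq0$.

\subsection{Spherical Harmonics}
Let $\cH^{p,q}\subset C^\infty(\Sigma,\C)$ consist of the functions which are spherical harmonics of bidegree $(p,q)$ on each fiber. We say that they have weight $p-q$. The geodesic vector field splits as $\eta_++\eta_-$, where $\eta_+$ and $\eta_-$ differentiate along the $(1,0)$- and $(0,1)$-parts of $v$. On each complex geodesic these are the operators of Guillemin and Kazhdan \cite{GK}. They satisfy
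\[
\eta_+\cH^{p,q}\subset\cH^{p+1,q}\oplus\cH^{p,q-1},\qquad \eta_-=\overline{\eta_+}=-\eta_+^*,\qquad [\eta_-,\eta_+]=\tfrac12\kappa k\ \text{ in weight }k .
\]
Functions of weight zero are functions on the complex projectivization $P$ of $TQ$. The manifold $P$ is foliated by the complex geodesics, and $\Delta=4\eta_+\eta_-\leq0$ is the Laplacian along the leaves. We write $\cP=\bigoplus_j\cH^{j,j}$ for the space of fiberwise polynomial functions on $P$. Given a deformation, we put $\sigma_0(v)=\sigma(v,Jv)$ and decompose by weights
\[
h(v,v)=h_2+h_0+h_{-2},\qquad h_2\in\cH^{2,0},\quad h_0\in\cH^{0,0}\oplus\cH^{1,1},\quad h_{-2}\in\cH^{0,2}.
\]

For $\kappa=\pm1$, the unitary frame bundle of $Q$ is $\Gamma\backslash G$, where $G=PU(m+1)$ or $PU(m,1)$, and $Q=\Gamma\backslash G/K$ with $K=U(m)$. We decompose $L^2(\Gamma\backslash G)$ into an orthogonal sum of irreducible representations $\cU$. Tensors are $K$-equivariant functions on $\Gamma\backslash G$, so they have components in each $\cU$. Taking components preserves smoothness and commutes with all the linear operators below. Every irreducible representation of $K$ occurs at most once in $\cU$, see \cite{Ko}, so that
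\begin{equation}\label{e:multiplicity}
\dim(\cU\cap\cH^{p,q})\leq1 .
\end{equation}

\subsection{A Formula for the X-Ray Transform}
We measure a geodesic disc in a leaf by $a=\text{area}/4\pi$, and put $E=a(1-\kappa a)$ and $E'=1-2\kappa a$. The boundary of the disc has length $4\pi\sqrt E$ and geodesic curvature $E'/(2\sqrt E)$. For $u\in C^\infty(P)$, let $M_{-1}u$ be the mean of $u$ over the circle with parameter $a$, as a function of the center. For $k\geq0$, let $M_ku$ be the primitive of $M_{k-1}u$ in the variable $a$ which vanishes at $a=0$. Thus $M_ku$ integrates the circle means with parameter $t\in[0,a]$ against $(a-t)^k/k!$.

The operators $M_k$ commute with $\Delta$. Green's formula reads $E\,\partial_aM_{-1}=\Delta M_0$, and integrating it $k$ times gives
\begin{equation}\label{e:recurrence}
\big(\Delta+\kappa k(k+1)\big)M_k=E\,M_{k-2}-kE'M_{k-1},\qquad k\geq1 .
\end{equation}
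We now fix $a$ so that $b=E'/(2\sqrt E)$. Each orbit $\gamma$ bounds a disc $D$ with parameter $a$, and the center of $D$ identifies the space of orbits with $P$. Moreover $\cI_{\mu_0}f$ is the differential of
\[
If=\tfrac12\int_\gamma h(\dot\gamma,\dot\gamma)\,ds-\int_D\sigma .
\]

\begin{lemma}\label{l:formula}
Let $\mathsf K(f)=(\Delta+2\kappa)h_0-4(\eta_-^2h_2+\eta_+^2h_{-2})$ and $\mathsf B(f)=bh_0-\sigma_0$. Then
\begin{equation}\label{e:formula}
\begin{aligned}
\frac{If}{4\pi}&=\frac{\sqrt E}2M_{-1}h_0-\frac2{\sqrt E}M_1(\eta_-^2h_2+\eta_+^2h_{-2})-M_0\sigma_0\\
&=\frac1{2\sqrt E}M_1\mathsf K(f)+M_0\mathsf B(f).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Let $w$ be the radial function on the leaf which equals $(a-t)/\sqrt E$ on the circle with parameter $t\leq a$ and vanishes outside $D$. Its distributional Hessian is the sum of a multiple of the metric and of $\nu\otimes\nu\,\delta_\gamma$, where $\nu$ is the unit normal of $\gamma$. The traceless part $h^\circ$ of the restriction of $h$ to the leaf therefore satisfies
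\[
\int_\gamma h^\circ(\dot\gamma,\dot\gamma)=-\int_\gamma h^\circ(\nu,\nu)=-\int_Dw\,\dv\dv h^\circ .
\]
Since $\dv\dv h^\circ=4(\eta_-^2h_2+\eta_+^2h_{-2})$, the first equality follows. The second is \eqref{e:recurrence} for $k=1$.
\end{proof}

\subsection{The Separation Principle}
We have $M_k=\varphi_k(\Delta)$, where the entire function $\varphi_k(\lambda)$ is the spherical transform of the kernel of $M_k$. The zeros of $\varphi_{-1}$ are the radial Dirichlet eigenvalues of $D$. There are infinitely many, and none of them is a zero of $\lambda\varphi_0=E\,\partial_a\varphi_{-1}$, by uniqueness for the radial differential equation. So $\varphi_0/\varphi_{-1}$ is not rational. By \eqref{e:recurrence} and induction,
\begin{equation}\label{e:irrational}
\varphi_{k+1}/\varphi_k\text{ is not a rational function of }\lambda,\qquad k\geq-1 .
\end{equation}

\begin{lemma}\label{l:eigen}
Let $\kappa=-1$. Every smooth eigenfunction of $\Delta$ on $P$ is constant. If $\cU$ is non-trivial and $\cU\cap\cP\neq0$, then $\cU\cap\cP$ is the free $\C[\Delta]$-module generated by an element of lowest bidegree.
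\end{lemma}
\begin{proof}
On $\Gamma\backslash G$, the real and imaginary parts of $\eta_+$ generate a subalgebra $\mathfrak h\cong\mathfrak{su}(1,1)$ of $\mathfrak g=\mathfrak{su}(m,1)$. In weight $k$ its Casimir operator is
\[
\Omega=4\eta_+\eta_-+k^2-k=4\eta_-\eta_++k^2+k .
\]
So $\Omega=\Delta$ in weight zero, and $\Omega+\frac14\leq0$ in weights $\pm\frac12$. Let $\mathfrak n\subset\mathfrak g$ be the off-diagonal part for the splitting $\C^{1,1}\oplus\C^{m-1}$. It generates $\mathfrak g$ because $m\geq2$, and $\mathfrak n_\C$ is a sum of two-dimensional representations of $\mathfrak h$.

Suppose that $\Delta u=s(s-1)u$ with $s(s-1)<0$, so that $0<\re s<1$. For $Y\in\mathfrak n_\C$, the function $Yu$ has weights $\pm\frac12$. It lies in a quotient of the tensor product of $\mathfrak n_\C$ with the $\mathfrak h$-module generated by $u$. The Casimir operator on such a tensor product satisfies
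\[
\big(\Omega+\tfrac14-s^2\big)\big(\Omega+\tfrac14-(s-1)^2\big)=0 .
\]
Neither $s^2$ nor $(s-1)^2$ belongs to $(-\infty,0]$, so both factors are injective in weights $\pm\frac12$. Thus $Yu=0$, and $u$ is constant. If instead $\Delta u=0$, then $u$ is invariant under the geodesic flow, which is ergodic.

For the last claim, recall \eqref{e:multiplicity} and note that $\Delta$ raises the bidegree by at most $(1,1)$. If it failed to raise the bidegree of some non-zero element of $\cU\cap\cH^{j,j}$, it would have a finite-dimensional invariant subspace in $\cU\cap\cP$. It would then have a non-constant smooth eigenfunction.
\end{proof}

\begin{proposition}\label{p:separation}
Let $\kappa\leq0$, $k\geq0$ and $u,u'\in\cP$. If $M_ku+M_{k+1}u'$ is constant, then $u$ and $u'$ are parallel. For $\kappa=-1$ this means that they are constant.
\end{proposition}
\begin{proof}
Let $\kappa=0$ and pass to a covering torus. The Fourier coefficients of $u$ and $u'$ at a frequency $\xi\neq0$ are polynomials in $v$. Every unit vector lies on a circle $\cos\theta\,v_1+\sin\theta\,v_2$ with $v_1\in\C\xi$ and $v_2\perp\C\xi$. Along this circle $\Delta$ acts as multiplication by $\lambda=-|\xi|^2\cos^2\theta$. Unless both coefficients vanish on the circle, $\varphi_{k+1}/\varphi_k$ is a rational function of $e^{i\theta}$. It then has a limit in the Riemann sphere as $\lambda\to\infty$, contradicting \eqref{e:irrational}.

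Let $\kappa=-1$, and suppose that the components of $u$ and $u'$ in a non-trivial $\cU$ are not both zero. By Lemma \ref{l:eigen} they equal $p(\Delta)u_0$ and $q(\Delta)u_0$ for polynomials $p,q$. Then $\Theta(\Delta)u_0=0$, where $\Theta=p\varphi_k+q\varphi_{k+1}$ is not identically zero by \eqref{e:irrational}. The spectral measure of $u_0$ is supported on the discrete zero set of $\Theta$. Let $\lambda_0$ be one of its atoms, and let $d$ be the order of vanishing of $\Theta$ there.

By the Paley--Wiener theorem on the hyperbolic plane \cite{He}, the function $\Theta_0=\Theta/(\lambda-\lambda_0)^d$ is again the spherical transform of a compactly supported radial distribution. Hence $\Theta_0(\Delta)u_0$ is smooth. It is also a non-zero eigenfunction of $\Delta$ in $\cU$, which contradicts Lemma \ref{l:eigen}.
\end{proof}

\section{Theorem \ref{thmC}, Step 2: The Infinitesimal Deformations}\label{s:linear}

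Let $\cK_0$ be the span of $(g,0)$ and $(0,\omega)$. Let $\cK_{\mathrm{hol}}$ consist of the pairs $(2\re\mathsf h,2\re\mathsf s)$, where $\mathsf h$ is a holomorphic symmetric two-tensor and $\mathsf s$ is a holomorphic two-form. Such pairs are divergence-free deformations, and $I$ annihilates them by \eqref{e:formula}.

\begin{proposition}\label{p:kernel}
If $\kappa=1$, then $\cK=\cK_0$. If $\kappa=0$, then $\cK$ consists of the parallel deformations for which $\mathsf B(f)$ is constant. If $\kappa=-1$, then $\cK=\cK_0\oplus\cK_{\mathrm{hol}}$.
\end{proposition}

The listed spaces are contained in $\cK$ by \eqref{e:formula}. If $\mathcal L_Wg$ is divergence-free, then $W$ is a Killing field and preserves the harmonic form $\omega$. So it suffices to show that every $f$ with $If$ constant belongs to the listed space modulo Lie derivatives. Note that if the one-form dual to $W$ has weight components $w_{\pm1}$, then $\mathcal L_Wg$ has components $2\eta_\pm w_{\pm1}$ in weights $\pm2$, and $2(\eta_-w_1+\eta_+w_{-1})$ in weight zero.

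\begin{proof}[Proof for $\kappa\leq0$]
The orthogonal projection onto parallel tensors commutes with $I$, so we may assume that $f$ has no parallel part. The operator $\eta_+\colon\cH^{1,0}\to\cH^{2,0}$ has injective symbol. After subtracting a Lie derivative, we may therefore assume that the $(2,0)$-part $\mathsf h$ of $h$ satisfies $\sum_i\nabla_{\bar\imath}\mathsf h_{ij}=0$ in a unitary frame. Proposition \ref{p:separation} and \eqref{e:formula} give $\mathsf K(f)=\mathsf B(f)=0$.

Antiholomorphic covariant derivatives commute with each other. Hence all the tensors $\nabla_{\bar l_1}\cdots\nabla_{\bar l_k}\mathsf h_{ij}$ are trace-free, that is, $\eta_-^kh_2\in\cH^{2,k}$. Comparing bidegrees, we get
\[
\langle\eta_-^2h_2,h_0\rangle=\langle\eta_-^3h_2,\eta_-h_0\rangle=\langle\eta_-^4h_2,h_{-2}\rangle=0 .
\]
So $\eta_-^2h_2$ is orthogonal to the other terms of $\mathsf K(f)$, and it vanishes together with its conjugate. Then $(\Delta+2\kappa)h_0=0$. This gives $h_0=0$, by $\Delta\leq0$ if $\kappa=-1$ and by Fourier series if $\kappa=0$. Now $\mathsf B(f)=0$ shows that $\sigma$ has no $(1,1)$-part. As $\sigma$ is closed, its $(2,0)$-part is holomorphic.

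It remains to see that $T_{\bar kij}=\nabla_{\bar k}\mathsf h_{ij}$ vanishes. We know that $T$ is trace-free and that $\nabla_{\bar l}T=0$. On one-forms, the curvature acts by
\[
[\nabla_{\bar l},\nabla_k]\alpha_i=c\kappa(\delta_{kl}\alpha_i+\delta_{il}\alpha_k),\qquad
[\nabla_{\bar l},\nabla_k]\alpha_{\bar\imath}=-c\kappa(\delta_{kl}\alpha_{\bar\imath}+\delta_{ik}\alpha_{\bar l}),
\]
with $c>0$. For $Z_{ij}=\sum_k\nabla_kT_{\bar kij}$ this gives $\nabla_{\bar l}Z_{ij}=-c\kappa(m-1)T_{\bar lij}$. Pairing with $T$ we obtain $\|Z\|_{L^2}^2=c\kappa(m-1)\|T\|_{L^2}^2\leq0$. Thus $Z=0$, and $\|T\|_{L^2}^2=-\langle Z,\mathsf h\rangle=0$. We have shown that $f\in\cK_{\mathrm{hol}}$. For $\kappa=0$ holomorphic tensors are parallel, so $f=0$.
\end{proof}

\begin{proof}[Proof for $\kappa=1$]
The component of $f$ in the trivial representation lies in $\cK_0$. We show that a complex deformation $f$ in a non-trivial $\cU$ with $If=0$ is a Lie derivative. This suffices, since the components of an element of $\cK$ are divergence-free. Here $\sigma=d\alpha$ with $\alpha$ in $\cU$, and $\sigma_0=2i(\eta_-\alpha_1-\eta_+\alpha_{-1})$.

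We use two consequences of the Gelfand--Tsetlin formulas \cite[Section 2]{Mo}. First, the pairs $(p,q)$ with $\cU\cap\cH^{p,q}\neq0$ form a rectangle $[p_0,p_1]\times[q_0,q_1]$; choose generators $u_{p,q}$. Second, $\eta_+u_{p,q}$ has a non-zero component along $u_{p+1,q}$ if $p<p_1$, and $\eta_-u_{p,q}$ has a non-zero component along $u_{p,q+1}$ if $q<q_1$.

The $u_{p,q}$ span an $\mathfrak{su}(2)$-module with weights $p-q$. Counting weights shows that it contains each spin $l$ from $|p_0-q_0|$ to $L=p_1-q_0=q_1-p_0$ exactly once. By conjugation we may assume $p_0\geq q_0$. Then $u_{p_0,p_0}$ is a cyclic vector for $\Delta$ in weight zero, so it has a non-zero component in each of these spins. In spin $l$ we have $\Delta=-l(l+1)$, and $\varphi_{-1}$ is the Legendre polynomial $P_l(1-2a)$. Hence
\begin{equation}\label{e:legendre}
(\varphi_{-1},\varphi_0)=(1,a),\quad(E',E),\quad(1-6E,\,EE')\qquad\text{for }l=0,1,2,
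\end{equation}
and $\varphi_1=E^2/2$ for $l=2$. Since $f=0$ when $p_0+q_0>2$, there are four cases. In each we use the first line of \eqref{e:formula}.

If $(p_0,q_0)=(1,1)$, only $h_0$ can be non-zero, and the equation in spin $0$ gives $f=0$. If $(p_0,q_0)=(2,0)$, only $h_2$ can be non-zero, and the equation in spin $2$ gives $f=0$.

Let $(p_0,q_0)$ be $(0,0)$ or $(1,0)$. Subtracting a Lie derivative, we achieve $h_{\pm2}=0$. The function $u=\eta_-u_{1,0}$ has a non-zero component in each spin $1,\dots,L$. Both $\sigma_0$ and $h_0$ are multiples of $u$; in the case $(0,0)$ we use here the equation in spin $0$. The two coefficients determine $f$. If $L\geq2$ they vanish, because the pairs in \eqref{e:legendre} for $l=1,2$ have determinant $2E^2\neq0$. If $L=1$, the equation in spin $1$ leaves at most a line of solutions. In that case $\eta_+u_{1,0}=0$, so this line is spanned by the Lie derivative along the vector field dual to $u_{1,0}$.
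\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC} for $\kappa\geq0$]
We exhibit a manifold $\mathcal M$ of standard systems through $\mu_0$ which satisfy the gauge condition, with tangent space $\cK$. For $\kappa=1$, take a neighborhood of $\mu_0$ in $\cK_0$. For $\kappa=0$, the constant pairs on $\R^{2m}$ for which $B^2$ is a negative scalar form one orbit of $GL(2m,\R)\times\R_{>0}$, of dimension $3m^2+1$. Its tangent space is contained in $\{\mathsf B=\text{const}\}$, which has the same dimension. Let $\mathcal M$ be the fixed set of the finite holonomy group of $Q$ in this orbit.

The map $\mu\mapsto\Pi(\mu-\mu_0)$ sends each neighborhood of $\mu_0$ in $\mathcal M$ onto a neighborhood of zero in $\cK$. By Theorem \ref{thmB}, every nearby Zoll system which satisfies the gauge condition lies in $\mathcal M$.
\end{proof}

\section{Theorem \ref{thmC}, Step 3: The Second-Order Obstruction}\label{s:second}

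Now $\kappa=-1$, so that $Q$ is a quotient of the unit ball of $\C^m$ and $b>1$.

\subsection{The Second-Order Equation}
On periodic normal fields along an orbit, let $\cJ^{-1}$ invert $\cJ$ on the orthogonal complement of its kernel and vanish on the kernel. Define a function on the space of orbits by
\[
\cQ(f)=-\tfrac18\int_\gamma h(\dot\gamma,\dot\gamma)^2\,ds-\tfrac12\langle\cJ^{-1}\cE(f),\cE(f)\rangle_{L^2}.
\]

\begin{lemma}\label{l:secondorder}
If Theorem \ref{thmC} fails at $\mu_0$, then there are a non-zero $f\in\cK_{\mathrm{hol}}$ and a smooth deformation $f'$ such that
\begin{equation}\label{e:secondorder}
If'+\cQ(f)=\mathrm{const}.
\end{equation}
\end{lemma}
\begin{proof}
Take non-standard Zoll systems $\mu_j\to\mu_0$ satisfying the gauge condition. The $L^2$-projection $\nu_j$ of $\mu_j$ onto $\cK_0$ is standard for large $j$. Put $f_j=\mu_j-\nu_j$, $t_j=\|f_j\|>0$ and $r_j=f_j-\Pi f_j$. The deformation $\Pi f_j$ lies in $\cK_{\mathrm{hol}}$, so $I_{\nu_j}$ annihilates it. Lemma \ref{l:quadratic}, \eqref{e:estimate} and \eqref{e:interpolation} give
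\[
|r_j|_{-1}\leq Ct_j^2,\qquad \|r_j\|\leq Ct_j^{4/3}.
\]
Along a subsequence, $f_j/t_j$ converges in $C^3$ to a non-zero $f\in\cK_{\mathrm{hol}}$, and $r_j/t_j^2$ converges weakly to some $f'$.

Let $\gamma$ be an orbit of $\nu_j$, and let $\gamma_y$ be the orbit of $\mu_j$ given by Lemma \ref{l:quadratic}. We compute the action with the disc $D$ and a thin annulus. Using $\cJ y=-\cE(f_j)+O(t_j^2)$, we get
\[
\begin{aligned}
\mathcal A_{\mu_j}(\gamma_y)&=\mathcal A_{\mu_j}(\gamma)+\langle\cE(f_j),y\rangle+\tfrac12\langle\cJ y,y\rangle+O(t_j^3)\\
&=\mathcal A_{\nu_j}(\gamma)+I_{\nu_j}r_j+\cQ_{\nu_j}(f_j)+O(t_j^3).
\end{aligned}
\]
The action is constant on a connected smooth family of critical loops, so neither $\mathcal A_{\mu_j}(\gamma_y)$ nor $\mathcal A_{\nu_j}(\gamma)$ depends on $\gamma$. Dividing by $t_j^2$ and passing to the limit gives \eqref{e:secondorder} in the sense of distributions. By Proposition \ref{p:elliptic}, $f'$ is smooth.
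\end{proof}

Write $f=(2\re\mathsf h,2\re\mathsf s)$. For a unit vector $v$, define linear forms on $(\C v)^\perp$ by
\[
A(w)=(\nabla_w\mathsf h)(v,v)-\tfrac23(\nabla_v\mathsf h)(v,w),\qquad H(w)=\mathsf h(v,w),\qquad S(w)=\mathsf s(w,v).
\]
Their Hermitian products are fiberwise polynomial functions on $\Sigma$.

\begin{lemma}\label{l:Q}
There are $c\neq0$ and $\Phi_k\in\cP$ such that $\cQ(f)=cM_3|A|^2+\sum_{k=-1}^2M_k\Phi_k$. If $\mathsf h=0$, then $\cQ(f)=c'M_1|S|^2$ with $c'\neq0$.
\end{lemma}
\begin{proof}
Choose ball coordinates in which the leaf is $\{(\zeta,0)\}$ and the orbit is $\zeta=\sqrt\rho\,e^{i\theta}$. The circle $|\zeta|^2=s$ has parameter $t=s/(1-s)$, so $\rho=a/(1+a)$. In this proof $w\in\{2,\dots,m\}$, and all constants depend only on $a$. Along the leaf, $|\partial_1|^2$ and $|\partial_w|^2$ are proportional to $(1-s)^{-2}$ and $(1-s)^{-1}$, and $\Gamma^1_{11}=2\Gamma^w_{1w}=2\bar\zeta/(1-s)$. The Christoffel symbols cancel in $A$, so the coordinate components of our tensors are holomorphic in $\zeta$:
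\[
\begin{aligned}
\mathsf h_{11}&=\sum_{j\geq2}q_j\zeta^{j-2},& \partial_w\mathsf h_{11}-\tfrac23\partial_1\mathsf h_{1w}&=\sum_{j\geq2}A_j\zeta^{j-2},\\
\mathsf h_{1w}&=\sum_{j\geq1}H_j\zeta^{j-1},& \mathsf s_{w1}&=\sum_{j\geq1}S_j\zeta^{j-1}.
\end{aligned}
\]
We regard $A_j,H_j,S_j$ as vectors in $\C^{m-1}$, indexed by $w$, and put $A_1=0$.

Displace the orbit to $z_1=\zeta(1+y_1(\theta))$, $z_w=y_w(\theta)$, with $y_1$ real. The Hessian of the action is of second order and invariant under $U(1)\times U(m-1)$. Its kernel contains $y_1=\cos\theta,\sin\theta$ and $y_w=1,e^{i\theta}$, which come from Killing fields. It is therefore diagonal in the Fourier modes $e^{ij\theta}$, with eigenvalues proportional to $j^2-1$ for $y_1$ and to $j(j-1)$ for $y_w$.

Next we vary $\re\int\mathsf h(\gamma',\gamma')|\gamma'|^{-1}d\theta-\int_D\sigma$ and integrate by parts. In the direction $y_1$ we obtain $\re\int y_1\sum_j(c_1j+c_0)q_j\zeta^jd\theta$ for some constants $c_0,c_1$. In the direction $y_w$, the speed $|\gamma'|=\ell/2\pi$ is unchanged to first order, and we obtain $-\re\int y_w\sum_j\cE_j\zeta^jd\theta$ with
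\[
\cE_j=\frac{2\pi}\ell\Big(A_j-\tfrac23(2j+1)H_j\Big)+2iS_j .
\]
These terms pair with the modes $e^{-ij\theta}$. Since $\int_\gamma h_2^2\,ds=0$, we conclude that
\begin{equation}\label{e:Qseries}
\cQ(f)=-\frac\ell4M_{-1}|h_2|^2-c_2\sum_{j\geq2}\frac{|c_1j+c_0|^2}{j^2-1}|q_j|^2\rho^j-c_3\sum_{j\geq1}\frac{|\cE_j|^2}{j(j+1)}\rho^j,\qquad c_3>0 .
\end{equation}

We expand the coefficients in partial fractions and use the following identity. If $\bar\Phi=(1-s)^d\sum_{j\geq j_0}\gamma_js^{j-j_0}$ and $1\leq i+j_0\leq d-1$, then
\begin{equation}\label{e:kernel}
\sum_j\frac{\gamma_j\rho^{j+i}}{j+i}=\int_0^at^{i+j_0-1}(1+t)^{d-i-j_0-1}\,\bar\Phi\,dt .
\end{equation}
The kernel is a monic polynomial of degree $d-2$. So if $\bar\Phi$ is the circle mean of a function $\Phi$, the right-hand side is a combination of $M_0\Phi,\dots,M_{d-2}\Phi$. A constant term in the partial fractions contributes a multiple of $M_{-1}\Phi$. There are four types of terms.

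(a) For $|q_j|^2$, take $\Phi=|h_2|^2$, $(d,j_0)=(4,2)$ and $i=\pm1$. Only $M_k$ with $k\leq2$ occur.

(b) For the products of $H_j$ and $S_j$, take the corresponding products of $H$ and $S$, with $(d,j_0)=(3,1)$ and $i=0,1$. Only $k\leq1$ occurs. For $|S_j|^2$ the total kernel is $(1+t)-t/\rho=(a-t)/a$, which proves the last claim of the lemma.

(c) The coefficient of $\langle A_j,H_j\rangle$ is a combination of $1/j$ and $1/(j+1)$. The function $\langle A,H\rangle$ has weight one and defines a one-form on the leaf. Its integral over $|\zeta|^2=s$ is proportional to $(1-s)^3\sum\langle A_j,H_j\rangle s^{j-1}$. By Stokes' theorem, this is also proportional to the integral of $\eta_-\langle A,H\rangle\in\cP$ over the enclosed disc. Thus \eqref{e:kernel} with $(d,j_0)=(3,1)$ gives only $M_1$ and $M_2$. The same holds for $\langle A_j,S_j\rangle$.

(d) For $|A_j|^2$, take $\Phi=|A|^2$, $(d,j_0)=(5,2)$ and $i=0,1$. The total kernel is cubic with leading coefficient $1-1/\rho\neq0$.
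\end{proof}

\subsection{A Density Argument}
Let $\mathcal T$ be the space of holomorphic symmetric two-tensors on the ball, or the space of holomorphic two-forms.

\begin{lemma}\label{l:density}
Let $\mathcal D_0$ be a $K$-invariant Hermitian form on $\mathcal T$ which depends only on a finite jet at the origin. Suppose that a non-zero $\Gamma$-invariant $\mathsf t\in\mathcal T$ satisfies $\mathcal D_0(\psi^*\mathsf t,\psi^*\mathsf t)=0$ for all $\psi\in G$. Then $\mathcal D_0$ vanishes on $z_1^2\,dz_1^2$ in the symmetric case, and on $dz_1\wedge dz_2$ in the alternating case.
\end{lemma}
\begin{proof}
Transporting $\mathcal D_0$ by $G$ gives an invariant bidifferential operator $\mathcal D$ with values in functions. By the first fundamental theorem for $U(m)$, it is a combination of metric contractions of covariant derivatives. So its coefficients are polynomials in $z$, $\bar z$ and $(1-|z|^2)^{-1}$. Consequently $\mathcal D(\mathsf t_1,\mathsf t_2)$ is the restriction to the diagonal of a function $\mathcal D(\mathsf t_1,\mathsf t_2)(z,\bar w)$, holomorphic in $z$ and antiholomorphic in $w$. Invariance and the identity $\mathcal D(\mathsf t,\mathsf t)=0$ extend off the diagonal.

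Let $N$ be a large multiple of $m+1$. The function $(1-z\cdot\bar w)^N$ is a negative power of the Bergman kernel. It is thus an invariant section of $\Lambda\boxtimes\bar\Lambda$, where $\Lambda$ is a power of the anticanonical bundle. For fixed $w$ and $\mathsf t_2$, consider the operator
\[
\mathsf t_1\longmapsto(1-z\cdot\bar w)^N\,\mathcal D(\mathsf t_1,\mathsf t_2)(z,\bar w)
\]
from $\mathcal T$ to sections of $\Lambda$. These operators have bounded order, and their coefficients are polynomials in $z$ of bounded degree. The group $G$ permutes them up to scalars. Hence they span a finite-dimensional representation of $G$, in which the annihilator of $\mathsf t$ is a $\Gamma$-invariant subspace. By the Borel density theorem \cite{Bo}, a subspace invariant under a lattice of the connected non-compact simple group $G$ is $G$-invariant.

It follows that $\mathcal D(\psi^*\mathsf t,\mathsf t)=0$ for all $\psi\in G$. By invariance and continuity, $\mathcal D$ vanishes on the closed complex span $\mathcal T'$ of the $G$-orbit of $\mathsf t$, for locally uniform convergence. Some element of $\mathcal T'$ is non-zero at the origin. Its constant term is a Fourier component for the action $z\mapsto e^{i\theta}z$, so it lies in $\mathcal T'$. Since $K$ acts irreducibly on the constant tensors, $\mathcal T'$ contains them all. Finally, $\mathcal T'$ is preserved by the Lie derivative along $z_1\sum_iz_i\partial_i\in\mathfrak g_\C$, which sends $z_1^kdz_1^2$ to $(k+4)z_1^{k+1}dz_1^2$.
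\end{proof}

\subsection{The End of the Proof}

\begin{lemma}\label{l:noh}
Equation \eqref{e:secondorder} implies $\mathsf h=0$.
\end{lemma}
\begin{proof}
By Lemmas \ref{l:formula} and \ref{l:Q} and by \eqref{e:recurrence} for $k=1,2$, the equation takes the form
\[
M_1\Psi_1+M_2\Psi_2+cM_3|A|^2=\mathrm{const},\qquad\Psi_1,\Psi_2\in\cP .
\]
We eliminate $M_1$ with $EM_1=(\Delta-12)M_3+3E'M_2$ and apply Proposition \ref{p:separation} with $k=2$. After absorbing a constant, we find
\begin{equation}\label{e:divisible}
|A|^2=(\Delta-12)\Psi\qquad\text{for some }\Psi\in\cP .
\end{equation}
Fix $d\geq2$ such that $\Psi$ has bidegree at most $(d,d)$.

We first derive from \eqref{e:divisible} a condition on $\mathsf h$ alone. For a point $z$ of the ball and a complex line through it, put $x=(1-|z|^2)^{-1}$, let $y$ be the minimum of $x$ on the line, and put $\tau=y/x$. The squared cosine of the angle at $z$ between the line and the radial complex line is $(1-\tau)/|z|^2$. Hence the $K$-averages of $\Psi$ and $|A|^2$ have the form
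\[
\sum_{i\leq d}\tau^i\psi_i(x)\qquad\text{and}\qquad\sum_{i\leq d+1}\tau^i\chi_i(x),\qquad x>1 .
\]
On such functions $\Delta=\partial_x\,x(x-y)\,\partial_x$, with $y$ held fixed. Writing $\vartheta=x\partial_x$, we have
\[
(\Delta-12)(\tau^i\psi_i)=\tau^i(\vartheta-i+4)(\vartheta-i-3)\psi_i-\tau^{i+1}(\vartheta-i)^2\psi_i .
\]
The functions $\psi_i$ then cancel in a telescoping sum, and we get
\begin{equation}\label{e:compatibility}
\sum_iR_i(\vartheta)\chi_i=0,\qquad R_i(\vartheta)=\prod_{0\leq j<i}(\vartheta-j+4)(\vartheta-j-3)\prod_{i\leq j\leq d}(\vartheta-j)^2 .
\end{equation}
This holds for every $G$-translate of $\mathsf h$. The left-hand side makes sense for any element of $\mathcal T$, and each of its Laurent coefficients at $x=1$ is a $K$-invariant Hermitian form in a finite jet at the origin. If $\mathsf h\neq0$, Lemma \ref{l:density} shows that \eqref{e:compatibility} holds for $z_1^2\,dz_1^2$.

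We check that it does not. Up to a positive factor, averaging over $K$ amounts to taking the expectation for the tensor $\lambda^2d\lambda^2$, where $\lambda=\sum\xi_iz_i$ and the $\xi_i$ are independent standard complex Gaussians. Put $\epsilon=1/y=1-p^2$ with $p\geq0$. The automorphism
\[
z\longmapsto\frac{(\sqrt\epsilon\,z_1,\ p+z_2,\ \sqrt\epsilon\,z_3,\dots,\sqrt\epsilon\,z_m)}{1+pz_2}
\]
maps the leaf $\{(\zeta,0)\}$ to a line with the given value of $y$, on which $\tau=1-|\zeta|^2$. After pulling back, $\lambda=\sqrt\epsilon\,\xi_1\zeta+p\xi_2$ on the leaf. The components of $A$ are
\[
\tfrac23\lambda\,(\partial_1\lambda)^2\,\partial_w\lambda+\tfrac43\lambda^2\,\partial_1\lambda\,\partial_1\partial_w\lambda,
\]
where $\partial_1\lambda=\sqrt\epsilon\,\xi_1$, $\partial_2\lambda=\xi_2-p\lambda$, and $\partial_w\lambda=\sqrt\epsilon\,\xi_w$ for $w\geq3$. So $|A|^2$ is a positive constant times
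\[
\tau^5\epsilon^2|\xi_1|^4|\lambda|^2\Big(|\xi_2-3p\lambda|^2+\epsilon\sum_{w\geq3}|\xi_w|^2\Big).
\]
The expectation is a polynomial of degree five in $\epsilon=1/(\tau x)$. Only $9\tau^5\epsilon^2p^2|\xi_1|^4|\lambda|^4$ contributes to the top degree, and
\[
\mathbb E\big(|\xi_1|^4|\lambda|^4\big)=24\epsilon^2|\zeta|^4+24\epsilon p^2|\zeta|^2+4p^4 .
\]
The coefficient of $x^{-5}$ in the expectation is therefore $-36(1-6\tau+6\tau^2)$. At $\vartheta=-5$ we have $R_0\neq0$, $R_1=\frac8{25}R_0$ and $R_2=\frac4{25}R_0$. Thus $R_0-6R_1+6R_2=R_0/25\neq0$, and \eqref{e:compatibility} fails.
\end{proof}

\begin{lemma}\label{l:nos}
Equation \eqref{e:secondorder} implies $\mathsf s=0$.
\end{lemma}
\begin{proof}
We know that $\mathsf h=0$. By Lemmas \ref{l:formula} and \ref{l:Q} and Proposition \ref{p:separation}, the functions $\mathsf B(f')$ and $\mathsf K(f')+c|S|^2$ are constant, for some $c\neq0$. Take components in a non-trivial $\cU$ which contains a non-zero function $u$ on $Q$, and write $f'=(h',\sigma')$.

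By Kuga's lemma \cite[Chapter II]{BW}, the Hodge Laplacian acts on all forms in $\cU$ by the same scalar, which is non-zero since $u$ is not constant. So $\sigma'$ has a primitive in $\cU$. By \eqref{e:multiplicity}, this primitive is a combination of $\partial u$ and $\bar\partial u$. Hence $\sigma_0'$ and $h_0'=\sigma_0'/b$ are multiples of $\Delta u$. Moreover,
\[
16\,\eta_\mp^2\eta_\pm^2u=\Delta(\Delta-2)u\neq0,
\]
so $h'_{\pm2}$ is a multiple of $\eta_\pm^2u$ by \eqref{e:multiplicity}. Therefore $\mathsf K(f')$ is a multiple of $\Delta(\Delta-2)u$.

On the other hand $|S|^2\in\cH^{0,0}\oplus\cH^{1,1}$, so its component lies in the span of $u$ and $\Delta u$. By Lemma \ref{l:eigen} the functions $u,\Delta u,\Delta^2u$ are independent, and this component vanishes. We conclude that the fiberwise mean of $|S|^2$, which is a positive multiple of $|\mathsf s|^2$, is constant on $Q$.

If $\mathsf s\neq0$, apply Lemma \ref{l:density} to the Laplacian at the origin of the squared norm. It follows that $|dz_1\wedge dz_2|^2$ has vanishing Laplacian at the origin. But this function is proportional to $(1-|z|^2)^2(1-|z_1|^2-|z_2|^2)$, which has a non-degenerate maximum there.
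\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC} for $\kappa<0$]
By Lemmas \ref{l:noh} and \ref{l:nos}, equation \eqref{e:secondorder} has no solution with $f\neq0$. The theorem follows from Lemma \ref{l:secondorder}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
The standard systems are open among Zoll systems by Theorem \ref{thmC}. Suppose that standard systems $(g_j,b_j\omega_j)$ converge to a Zoll system. Their parallel complex structures subconverge, so the limit is a complex space form with $\beta=b\omega$. By Theorem \ref{thmA} and Lemma \ref{l:short}, the periods $2\pi/\sqrt{b_j^2+\kappa_j}$ stay bounded. Hence $b^2+\kappa>0$, and the limit is standard.
\end{proof}

\begin{thebibliography}{BMR}
\bibitem[Ad]{Ad} T.~Adachi, \emph{K\"ahler magnetic flows for a manifold of constant holomorphic sectional curvature}, Tokyo J. Math. 18 (1995).
\bibitem[AB21]{AB21} L.~Asselle and G.~Benedetti, \emph{Integrable magnetic flows on the two-torus: Zoll examples and systolic inequalities}, J. Geom. Anal. 31 (2021).
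\bibitem[AB22]{AB22} L.~Asselle and G.~Benedetti, \emph{Normal forms for strong magnetic systems on surfaces: trapping regions and rigidity of Zoll systems}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[ABB]{ABB} L.~Asselle, G.~Benedetti and M.~Berti, \emph{Zoll magnetic systems on the two-torus: a Nash--Moser construction}, Adv. Math. 452 (2024).
\bibitem[AL]{AL} L.~Asselle and C.~Lange, \emph{On the rigidity of Zoll magnetic systems on surfaces}, Nonlinearity 33 (2020).
\bibitem[As]{As} V.~Assenza, \emph{Magnetic curvature and existence of a closed magnetic geodesic on low energy levels}, Int. Math. Res. Not. (2024), arXiv:2309.03159.
\bibitem[BMR]{BMR} L.-B.~Beaufort, S.~Mu\~noz-Thon and S.~Richardson, \emph{Marked magnetic action rigidity}, arXiv:2604.08262.
\bibitem[BBS]{BBS} G.~Benedetti, J.~Bimmermann and S.~Sanjay, \emph{On the rigidity of Hamiltonians which are Zoll near a minimum, with an application to magnetic systems and almost-K\"ahler manifolds}, arXiv:2604.06951.
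\bibitem[Be]{Be} A.~L.~Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.
\bibitem[BP]{BP} J.~Bohr and G.~P.~Paternain, \emph{Zoll magnetic structures and ruled surfaces}, arXiv:2606.25173.
\bibitem[Bo]{Bo} A.~Borel, \emph{Density properties for certain subgroups of semi-simple groups without compact components}, Ann. of Math. 72 (1960).
\bibitem[BW]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[BuP]{BuP} K.~Burns and G.~P.~Paternain, \emph{Anosov magnetic flows, critical values and topological entropy}, Nonlinearity 15 (2002).
\bibitem[CDS]{CDS} C.~Croke, N.~Dairbekov and V.~Sharafutdinov, \emph{Local boundary rigidity of a compact Riemannian manifold with curvature bounded above}, Trans. Amer. Math. Soc. 352 (2000).
\bibitem[Eb]{Eb} D.~Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. 15, AMS, 1970.
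\bibitem[FLS]{FLS} U.~Frauenfelder, C.~Labrousse and F.~Schlenk, \emph{Slow volume growth for Reeb flows on spherizations and contact Bott--Samelson theorems}, J. Topol. Anal. 7 (2015).
\bibitem[GL]{GL} C.~Guillarmou and T.~Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019).
\bibitem[Gu]{Gu} V.~Guillemin, \emph{The Radon transform on Zoll surfaces}, Adv. Math. 22 (1976).
\bibitem[GK]{GK} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).
\bibitem[GS]{GS} V.~Guillemin and S.~Sternberg, \emph{Geometric asymptotics}, AMS, 1977.
\bibitem[He]{He} S.~Helgason, \emph{Geometric analysis on symmetric spaces}, 2nd ed., AMS, 2008.
\bibitem[Ki]{Ki} K.~Kiyohara, \emph{Riemannian metrics with periodic geodesic flows on projective spaces}, Japan. J. Math. 13 (1987).
\bibitem[Koi]{Koi} N.~Koiso, \emph{Rigidity and infinitesimal deformability of Einstein metrics}, Osaka J. Math. 19 (1982).
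\bibitem[Ko]{Ko} T.~H.~Koornwinder, \emph{A note on the multiplicity free reduction of certain orthogonal and unitary groups}, Indag. Math. 44 (1982).
\bibitem[Mo]{Mo} A.~I.~Molev, \emph{Gelfand--Tsetlin bases for classical Lie algebras}, Handbook of Algebra, vol.~4, Elsevier, 2006.
\bibitem[OA]{OA} OpenAI, \emph{The metric Blaschke theorem}, preprint, github.com/openai/math, 2026.
\bibitem[SU]{SU} P.~Stefanov and G.~Uhlmann, \emph{Integral geometry of tensor fields on a class of non-simple Riemannian manifolds}, Amer. J. Math. 130 (2008).
\bibitem[Ts]{Ts} C.~Tsukamoto, \emph{Infinitesimal Blaschke conjectures on projective spaces}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).
\end{thebibliography}

\end{document}
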